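# An Asymptotic Spectral Gap for Convex Obstacles in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the billiard flow outside three or more strictly convex obstacles in $\mathbb R^N$ satisfying the no-eclipse condition has a spectral gap: in a half-plane reaching beyond the critical line, its weighted zeta functions have no pole other than the first Pollicott–Ruelle resonance. All Hölder equilibrium states mix exponentially, and the prime orbit theorem holds with a power saving. For $N\ge3$ this was known only under additional hypotheses such as pinching. We deduce it from a theorem on arbitrary smooth basic sets, whose only hypothesis is that the temporal distance does not vanish to infinite order almost everywhere.

## 1. Introduction

The weighted zeta functions of Schütte and Weich [SW23] encode the Pollicott–Ruelle resonances of an open hyperbolic system together with its invariant Ruelle distributions. In the numerical appendix to that paper, written with Barkhofen, resonances of a 3-disc system return close to the critical line at high frequency. This leads the authors to the problem of asymptotic spectral gaps for open systems. For planar obstacles the existence of a gap follows from work of Stoyanov [St01]. In this paper we prove it for obstacles in every dimension. The dynamics may then be far from conformal, the invariant laminations are only Hölder continuous, and the trapped set may lie in submanifolds of its stable and unstable leaves.

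### 1.1. Statement of results

Let $\varphi_t$ be the flow of a $C^\infty$ vector field $X$ whose trapped set $K$ is a *basic set*. This means that $K$ is compact, hyperbolic, locally maximal and transitive, has dense closed orbits, and is not a single orbit. For a real Hölder function $V$ on $K$ we write $\Pr(V)$ for its pressure and $\mu_V$ for its equilibrium state. The weighted zeta function of a smooth function $f$ is
$$Z_f(\lambda)=\sum_\gamma\frac{e^{-\lambda T_\gamma}}{|\det(\mathrm{id}-\mathcal P_\gamma)|}\int_{\gamma^\#}f,\qquad \mathcal P_\gamma=\mathrm d\varphi_{-T_\gamma}\big|_{E_s\oplus E_u},$$
where $\gamma$ runs over the closed orbits, $T_\gamma$ is the period and $\gamma^\#$ the primitive orbit. By [DG16, SW23] it continues meromorphically to $\mathbb C$. The poles of $Z_1$ are exactly the resonances, and its residues are their multiplicities. Put
$$V_0=\partial_t\big|_{t=0}\log\big|\det \mathrm d\varphi_t|_{E_s}\big|,\qquad\lambda_1=\Pr(V_0).$$

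The *temporal distance* is the time needed to close up a quadrilateral of strong stable and strong unstable arcs. We say that it has *finite order* if, along a set of orbits of positive measure for some equilibrium state, its size on symbolic cylinders decays at most exponentially. See Definition 2.1.

**Theorem 1.1 (Spectral Gap for Open Hyperbolic Systems).** *Suppose that the temporal distance of $K$ has finite order. Then there is $\varepsilon>0$ such that the following hold.*

1. *The only resonance in $\{\operatorname{Re}\lambda>\lambda_1-\varepsilon\}$ is $\lambda_1$. For every smooth $f$, the function $Z_f(\lambda)-(\lambda-\lambda_1)^{-1}\int f\,\mathrm d\mu_{V_0}$ is holomorphic there.*
2. *For every Hölder $V$ and every $\alpha\in(0,1)$ there are $C,c>0$ such that, for all $f_1,f_2\in C^\alpha(K)$ and $t\ge0$,*
$$\Big|\int f_1\cdot f_2\circ\varphi_t\,\mathrm d\mu_V-\int f_1\,\mathrm d\mu_V\int f_2\,\mathrm d\mu_V\Big|\le Ce^{-ct}\|f_1\|_{C^\alpha}\|f_2\|_{C^\alpha}.$$
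3. *The number of primitive closed orbits of period at most $T$ is $\operatorname{li}(e^{hT})+O(e^{(h-\varepsilon)T})$, where $h=\Pr(0)$.*

Nothing is assumed about dimensions, expansion rates, regularity of the laminations or the shape of $K$. This generality is what our second theorem requires.

Let $O_1,\dots,O_r\subset\mathbb R^N$, with $r\ge3$ and $N\ge2$, be disjoint compact convex bodies with smooth boundaries and positive definite second fundamental forms. Assume the *no-eclipse condition*: the convex hull of any two of them meets no third one. The billiard flow in their complement is a smooth flow near its trapped set, in the smooth model of [DSW24].

**Theorem 1.2 (Spectral Gap for Convex Obstacles).** *Conclusions 1–3 hold for every such billiard.*

*Remark 1.3.* Some hypothesis is necessary in Theorem 1.1, because suspensions with locally constant roof never mix exponentially [Ru83, Po85]. Our proof uses compactness and gives no value for $\varepsilon$. The theorems concern classical resonances, and we make no claim about those of the Laplacian.

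### 1.2. Paper organization

Section 2 introduces the temporal distance and approximates it by smooth functions on a space of jets of stable manifolds. The use of such jets, and of a scale defined by the temporal distance itself, comes from Tsujii and Zhang [TZ23].

Section 3 contains the main new arguments. Locally, the jets lie in a submanifold of minimal dimension, whose curvature the dynamics can amplify without bound. Using Yomdin's parametrizations, we show that its geometry is nevertheless bounded at most times, outside a set of exponentially small measure. A volume argument controls smooth functions at those times.

In Section 4 we use this to find many places where the temporal distance is comparable to the wavelength. Section 5 turns these into cancellation by a version of Dolgopyat's method [Do98] and proves Theorem 1.1. Section 6 proves Theorem 1.2 and compares the results with earlier work.

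## 2. Geometric Setup

We fix the symbolic notation in Section 2.1 and construct the finite-dimensional model in Section 2.2. The letters $C,c$ denote positive constants, and $\theta<1$ denotes a rate that may be increased finitely many times.

### 2.1. Codings and Temporal Distance

By [Bo73, BR75], $K$ has a *coding*. It consists of a mixing two-sided subshift of finite type $(\Sigma,\sigma)$ and Hölder maps $\pi:\Sigma\to K$ and $\tau:\Sigma\to(0,\infty)$ with $\varphi_{\tau(\xi)}\pi\xi=\pi\sigma\xi$. The induced map from the suspension onto $K$ is finite-to-one and is an isomorphism for Hölder equilibrium states. Outside a proper closed invariant subset of $K$, it matches closed orbits bijectively and preserves their periods.

We write $\xi=yx$, with *past* $y=(\xi_i)_{i\le0}$ and *future* $x=(\xi_i)_{i\ge1}$. The cylinder $[w]$ is the set of futures beginning with the word $w$. All concatenations are assumed admissible. The temporal distance is
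$$\Delta(y,y';x,x')=\sum_{l\in\mathbb Z}\big[\tau(\sigma^lyx)-\tau(\sigma^ly'x)-\tau(\sigma^lyx')+\tau(\sigma^ly'x')\big],$$
and its size on a word is
$$D(w)=\max\{|\Delta(y,y';x,x')|:x,x'\in[w],\ y,y'\text{ arbitrary}\}.$$
Moving common letters from the futures to the pasts does not change $\Delta$. Neither does adding a Hölder coboundary to $\tau$. Moreover,
$$D(w)\le C\theta^{|w|},\qquad D(uwv)\le D(w).\tag{2.1}$$
For a given sequence $\xi$ we abbreviate $D(i,j)=D(\xi_i\dots\xi_j)$.

**Definition 2.1 (Finite Order).** The temporal distance has *finite order* if, for some coding and some Gibbs measure of a Hölder potential on $\Sigma$,
$$\limsup_{n\to\infty}\frac1n\log\frac1{D(1,n)}<\infty$$
on a set of positive measure.

We use the following standard facts about a Gibbs measure $\mu$. It has conditional measures $\mu_y$ on futures, defined for every past $y$, and conditioning $\mu_y$ on $[w]$ gives $\mu_{yw}$. Every admissible next letter has probability at least some $p_0>0$. For words $w$ that can follow $y$, the number $\mu_y[w]$ is uniformly comparable to $\mu[w]$. Birkhoff averages of continuous functions, for any power of $\sigma$, satisfy exponential large deviation bounds.

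### 2.2. A Finite-Dimensional Model

**Proposition 2.2 (Jet Model).** *There is $\theta_0<1$ with the following property. For every $p\in\mathbb N$ there are a Euclidean space $\mathbb J$ with closed unit ball $B$ and, for each past $y$, a map $\pi_y$ from futures to $\frac1{10}B$ and a smooth embedding $F_y:B\to B$ such that:*

1. *$\pi_y(x)$ is continuous in $(y,x)$, and $\pi_y(ax)=F_{ya}(\pi_{ya}(x))$ for every letter $a$.*
2. *$\|F_y'\|\le\theta$. The derivatives of $F_y$ of each order, and the Lipschitz constant of $F_y^{-1}$, are bounded uniformly in $y$.*
3. *If $y'$ and $y''$ share their last $l$ letters with $y$, and $l$ is large, there is $f\in C^\infty(B)$ with $\|f\|_{C^M}\le C_M$ for all $M$ and*
$$|\Delta(y',y'';x,x')-f(\pi_yx)+f(\pi_yx')|\le C\theta_0^{pl}\qquad\text{for all }x,x'.$$

*Proof.* Cover $K$ by finitely many flow boxes with coordinates $(u,s,t)$ and $X=\partial_t$. Choose them so that the local strong unstable manifolds are graphs $(s,t)=(\alpha_1(u),\alpha_2(u))$ and the local strong stable manifolds are graphs $(u,t)=(\beta_1(s),\beta_2(s))$, all with small slopes. These graphs have uniformly bounded derivatives of each order. They depend on the base point continuously in $C^\infty$ and Hölder continuously in $C^1$.

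Assign to each $\xi$ a box around $\pi\xi$, in a locally constant way. Subtract from $(s,t)$ the graph through $\pi\xi$, so that its strong unstable manifold becomes the $u$-axis. Let $\mathbb J$ be the space of $p$-jets at $s=0$ of maps $\beta$ with $\beta_2(0)=0$. We put the origin at the jet of the strong stable manifold of $\pi\xi$.

From the chart of $\sigma\xi$ to the chart of $\xi$, the map $\varphi_{-\tau(\xi)}$ has the form
$$(U(u,s),\,S(u,s),\,t+\rho(u,s)),\qquad S(u,0)=0,\quad\rho(u,0)=0.$$
It therefore induces a local diffeomorphism of $\mathbb J$ fixing the origin. Its derivative is block triangular with respect to the order of the jets. The diagonal blocks are $\partial_uU$ in order $0$ and
$$(\beta_1^{(k)},\beta_2^{(k)})\longmapsto(\partial_uU\,\beta_1^{(k)},\beta_2^{(k)})\circ\big((\partial_sS)^{-1}\big)^{\otimes k}$$
in order $k\ge1$. By hyperbolicity, products of these derivatives along orbits decay exponentially. After passing to Lyapunov inner products, which depend continuously on $\xi$, each map contracts a small ball. We rescale this ball to $B$.

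To a past $y$ we assign the chart of $\sigma^{-R_0}(y\,x(y))$, where $x(y)$ is a future depending only on the last letter of $y$. Let $\pi_y(x)$ be the jet of the strong stable manifold of $\pi\sigma^{-R_0}(yx)$, translated in $t$ so that $\beta_2(0)=0$. The transition from $ya$ to $y$ is one of the above contractions followed by a change of chart. That change tends to the identity as $R_0\to\infty$. Thus 1 and 2 hold for large $R_0$.

For 3, choose a strong unstable graph $\alpha$ in the weak unstable manifold determined by $y'$, and let $\beta$ be the strong stable graph determined by $x$. The point $\pi\sigma^{-R_0}(y'x)=(u,s,t)$ satisfies $s=\alpha_1(u)$ and $u=\beta_1(s)$. Two points of one weak stable manifold become asymptotic after a time shift equal to the difference of their values of $\beta_2(s)-t$. So the terms of $\Delta$ with index at least $-R_0$ add up to the alternating sum of $\beta_2(s)-t$ over the four corners. Likewise, the other terms give the alternating sum of $t-\alpha_2(u)$. Hence $\Delta$ is the alternating sum of $\beta_2(s)-\alpha_2(u)$.

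Now $\|\alpha_1\|_{C^1}\le C\theta_0^l$, with $\theta_0$ independent of $p$. Replacing $\beta$ by its Taylor polynomial therefore changes $\beta_2(s)-\alpha_2(u)$ by $O(\theta_0^{pl})$. By the implicit function theorem, the result is a smooth function of the jet with uniform bounds. Take for $f$ the difference of the functions belonging to $y'$ and $y''$. ∎

## 3. Smooth Functions on the Trapped Set

Fix a Gibbs measure $\mu$ and a model as in Proposition 2.2. We first study functions at times when the geometry is bounded (Sections 3.1 and 3.2). This yields a non-concentration estimate (Section 3.3), which in turn shows that the geometry is bounded at most times (Section 3.4).

Let $J_y$ be the image of $\pi_y$, and let $F_{y,w}$ be the composition of contractions that maps $J_{yw}$ onto $\pi_y[w]$. The chain rule and the inverse function theorem give a constant $\Lambda\ge1$, independent of $l$, such that each $F_y^{-1}$ is $e^\Lambda$-Lipschitz and
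$$\|\partial^lF_{y,w}\|\le C_l\theta^{|w|},\qquad\|\partial^lF_{y,w}^{-1}\|\le C_le^{\Lambda l|w|}\qquad(l\ge1).\tag{3.1}$$
For $\xi\in\Sigma$ let $y_j$ be its past up to time $j$, and let $z_j=\pi_{y_j}(\xi_{j+1}\xi_{j+2}\dots)$.

### 3.1. Thick and Tame Pasts

Let $d_M(\xi)$ be the least dimension of a $C^M$ submanifold containing $\pi_{y_0}[\xi_1\dots\xi_l]$ for some $l$. It is shift invariant, hence almost everywhere equal to a constant $d_M$. These constants are bounded and nondecreasing, so $d_M=d$ for all $M\ge M_0$. We have $d\ge1$ because the coding is finite-to-one.

**Definition 3.1 (Thick and Tame).** A past $y$ is *$q$-thick* if no $\pi_y[w]$ lies in a $C^q$ submanifold of dimension $d-1$. It is *$(M,L)$-tame* if there is an embedding $\Phi:B\to\mathbb J$ such that $\|\Phi\|_{C^M}\le L$, the inverse of $\Phi$ is $L$-Lipschitz, and $\Phi(J_y)$ lies in the coordinate subspace $\mathbb R^d$. We then write $\mathbf t:B\to\mathbb R^d$ for the first $d$ components of $\Phi$.

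Cylinders have positive conditional measure, so almost every past is $M_0$-thick. Straightening a submanifold that contains $\pi_y[w]$ and composing with $F_{y,w}$ shows that $yw$ is tame. By invariance of $\mu$, for every $M$,
$$\mu\{y\text{ is }(M,L)\text{-tame}\}\to1\qquad\text{as }L\to\infty.\tag{3.2}$$

Fix $M$ and $\xi$. For $f\in C^M(B)$ put $f_j=f\circ F_{y_0,\xi_1\dots\xi_j}$ and define three seminorms:

- $\omega_j(f)=\sup_{J_{y_j}}|f_j|$.
- $N_j(f)=\inf\{\|g\|_{C^M(B)}:g=f_j\text{ on }J_{y_j}\}$.
- $T^m_j(f)$ is the distance from the $m$-jet of $f_j$ at $z_j$ to the space of $m$-jets of $C^M$ functions vanishing on $\pi_{y_j}[\xi_{j+1}\dots\xi_{j+l}]$ for some $l$.

Norms of jets are maxima of derivatives. The first two seminorms depend only on the letters up to time $j$. The spaces of jets in the third correspond to each other under the maps $F$. Thus, for $j\le j'$ and $m<M$, (3.1) gives
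$$\omega_j\le N_j,\quad T_j^m\le T_j^{m+1}\le N_j,\quad N_{j'}\le CN_j,\quad T_j^m\le Ce^{\Lambda m(j'-j)}T^m_{j'}.\tag{3.3}$$
If the $m$-jet of $h$ vanishes at $z_0$, then Taylor's formula and (3.1) give
$$\|h_j\|_{C^M}\le C\theta^{(m+1)j}\|h\|_{C^M}.\tag{3.4}$$

**Lemma 3.2 (Functions at Tame Pasts).** *Let $M\ge2q+2$ and $m<M/2$, and let $y_0$ be $q$-thick and $(M,L)$-tame. With $C=C(M,L)$:*

1. *The $m$-jet of any $\tilde g\in C^M(\mathbb R^d)$ at $\mathbf t(z_0)$ has norm at most $C\,T_0^m(\tilde g\circ\mathbf t)$.*
2. *$N_R(f)\le C\big(T_0^m(f)+\theta^{(m+1)R}N_0(f)\big)$ for all $R\ge0$.*
3. *Let $y_0$ range over a compact set $\mathcal Y$ of $q$-thick pasts. For each $C_1$ there is $C_2$ such that $N_0(f)\le C_1T_0^m(f)$ implies $N_0(f)\le C_2\,\omega_0(f)$.*

*Proof.* Suppose that a $C^{M-1}$ function on $\mathbb R^d$ vanishes on $\mathbf t(\pi_{y_0}[w])$. Then its gradient vanishes there too, since otherwise a smaller cylinder would lie in a hypersurface, contrary to thickness. Repeating this, its $m$-jet vanishes there.

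For $g\in C^M(B)$, let $\tilde g$ be $g\circ\Phi^{-1}|_{\mathbb R^d}$, cut off outside a uniform neighborhood of $\mathbf t(J_{y_0})$. Then $\|\tilde g\|_{C^M}\le C\|g\|_{C^M}$, and $g=\tilde g\circ\mathbf t$ on $J_{y_0}$. By the first paragraph, the bounded map from the $m$-jet of $g$ to that of $\tilde g$ annihilates the subspace defining $T_0^m$. This proves 1.

For 2, choose $g$ nearly realizing $N_0(f)$. Split $\tilde g$ into its Taylor polynomial of degree $m$ at $\mathbf t(z_0)$ and a remainder. Apply 1 to the polynomial and (3.4) to the remainder.

If 3 fails, normalize $N_0(f)=1$ along a sequence of counterexamples. Pass to limits of the sequences $\xi$, and to $C^{M-1}$ limits of $\Phi$ and $\tilde g$. The limiting past $y$ lies in $\mathcal Y$. The limiting function vanishes on $\mathbf t(J_y)$ but has a nonzero $m$-jet at one of its points. This contradicts the first paragraph. ∎

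### 3.2. Regular Times

The factor $m+1$ in the next count will be essential in Section 4. It ensures that the total decrease of $\log\omega_j$ across long runs of exceptional times is small.

**Proposition 3.3 (Regular Times).** *Let $\mathcal Y$ be a compact set of $q$-thick pasts. Given $\varepsilon,A,\eta>0$ there is $M$, and for each $L$ there is $C$, such that the following holds for all large $n$ and all $\xi$. Let $\mathcal T$ be the set of $j\in[\varepsilon n,An]$ for which $y_j$ lies in $\mathcal Y$ and is $(M,L)$-tame. There are $m\le M$ and $\mathcal G\subset\mathcal T$ with*
$$(m+1)\,\#(\mathcal T\setminus\mathcal G)\le\eta n$$
*such that, whenever $\|f\|_{C^M}\le1$ and $j\le j'$ lie in $\mathcal G$,*
$$N_j(f)\le C\omega_j(f)+e^{-An},\qquad\omega_j(f)\le Ce^{\Lambda(m+1)(j'-j)}\big(\omega_{j'}(f)+e^{-An}\big).$$

*Proof.* Put $\epsilon_n=e^{-(A+1)n}$. Choose $m_0$ with $\theta^{(m_0+1)\varepsilon}\le e^{-A-1}$, and let $\mathcal Q$ be the space of polynomials of degree at most $m_0$ on $\mathbb J$. Let $M>\max(m_0,2q+2)$. On $\mathcal Q$ consider the norms
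$$\tilde N_j(P)=N_j(P)+\epsilon_n|P|,$$
and let $v_j$ be the logarithm of the volume of the unit ball of $\tilde N_j$. By (3.3), for all $j,R\ge0$,
$$-C\le v_j\le(A+1)n\dim\mathcal Q+C,\qquad v_{j+R}\ge v_j-C.$$

Let $R$ be large. For $j\in\mathcal T$, let $k_j$ be the number of integers $m\in[0,M/2)$ for which some $P\in\mathcal Q$ satisfies
$$T_j^m(P)+\epsilon_n|P|<\theta^{MR}\tilde N_j(P).$$
These integers are $0,\dots,k_j-1$. If $k_j\ge1$, then Lemma 3.2(2) with $m=k_j-1$ gives $P\ne0$ with $\tilde N_{j+R}(P)\le C\theta^{k_jR}\tilde N_j(P)$. So the new unit ball contains $C^{-1}$ times the old one, and also a vector of old norm $C^{-1}\theta^{-k_jR}$. Taking their convex hull gives
$$v_{j+R}-v_j\ge k_jR\log(1/\theta)-C,$$
with $C$ independent of $R$.

Sum the increments over $0\le j\le An$ and take $R\ge C$. For large $n$ we obtain
$$\sum_{0\le m<M/2}\#\{j\in\mathcal T:k_j>m\}=\sum_{j\in\mathcal T}k_j\le C_*n,\qquad C_*=\frac{(A+1)(\dim\mathcal Q+1)}{\log(1/\theta)}.$$
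The constant $C_*$ is independent of $M$ and $L$. Choose $M$ so that $\eta\sum_{0\le m<M/2}(m+1)^{-1}>C_*$. Then, for some $m<M/2$, the set $\mathcal G=\{j\in\mathcal T:k_j\le m\}$ has the required size.

Let $P$ be the Taylor polynomial of degree $m_0$ of $f$ at $z_0$. By (3.4), $N_j(f-P)\le C\epsilon_n$ for $j\ge\varepsilon n$. Hence
$$N_j(f)\le C\big(T_j^m(f)+\epsilon_n\big)\qquad(j\in\mathcal G).\tag{3.5}$$
Either $N_j(f)\le2C\epsilon_n$, or Lemma 3.2(3) applies. This gives the first inequality. The second follows from (3.5), then (3.3), then the first inequality at $j'$. ∎

### 3.3. Non-Concentration

A *$k$-piece of class $M$* is a map from $[0,1]^k$ to a Euclidean space whose derivatives of orders $1,\dots,M$ are bounded by $1$. For a piece $\psi$, let $S_\delta(\psi)$ be the image of the set where the smallest singular value of $\psi'$ is at most $\delta$. We use two theorems of Yomdin and Gromov [Yo87, Gr87].

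**(Y1)** A semialgebraic subset of a unit ball, of dimension at most $k$, is covered by $k$-pieces of class $M$ whose number is bounded in terms of $M$ and the complexity of the set.

**(Y2)** Let $g:[0,1]^k\to\mathbb J$ satisfy $\|\partial^Mg\|\le L$, with $L\ge1$. The preimage of a unit ball is covered by at most $C_ML^{k/M}$ pieces $\rho:[0,1]^k\to[0,1]^k$ such that each $g\circ\rho$ is a piece, all of class $M$.

Yomdin's iteration of (Y2) takes the following form here.

**Lemma 3.4 (Pulling Back Pieces).** *For a $d$-piece $\psi$ of class $M$, the set $\psi^{-1}(\pi_y[w])$ is covered by at most $C_Me^{2d\Lambda|w|/M}$ pieces $\rho$ such that each $F_{y,w}^{-1}\circ\psi\circ\rho$ is a piece of class $M$ in the interior of $B$.*

*Proof.* Follow one point of the cylinder in blocks of $R$ steps, and rescale a ball of small radius $r_R$ around each point of its orbit to unit size. Apart from a bounded number of final steps, the cylinder stays in these balls. If $r_R$ is small, each rescaled inverse block map has first derivative at most $e^{\Lambda R}$ and higher derivatives at most $1$. By (Y2), each block multiplies the number of pieces by at most $C_M'e^{d\Lambda R/M}$. Fix $R$ with $C'_M\le e^{d\Lambda R/M}$. The initial subdivision and the final steps cost a constant factor. ∎

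**Proposition 3.5 (Non-Concentration).** *There are $M_3,C,c$ such that, for every past $y$, every $d$-piece $\psi$ of class $M_3$ and every $\delta>0$,*
$$\mu_y\{x:\pi_y(x)\in S_\delta(\psi)\}\le C\delta^c.$$
*In particular, every past is $M_3$-thick.*

*Proof.* The last claim follows by regarding a $(d-1)$-piece as a degenerate $d$-piece. We prove the estimate in three steps.

**(1.) Hypersurfaces and typical sequences.** Choose a compact set $\mathcal Y$ of $M_0$-thick pasts of measure at least $0.9$. Let $M_1$ be given by Proposition 3.3 for $\varepsilon=\eta=0.1$ and $A=4\Lambda$. By (3.2), choose $L$ so that the $(M_1,L)$-tame pasts have measure at least $0.9$.

Let $M_2\ge M_1$, to be fixed in Step 2. Let $\Omega$ be the set of $\xi$ such that:

- $y_0$ is $M_0$-thick and $(M_2,L')$-tame;
- for every $n\ge n_0$, at least $0.7n$ of the pasts $y_1,\dots,y_n$ lie in $\mathcal Y$ and are $(M_1,L)$-tame.

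By (3.2) and the ergodic theorem, $\mu(\Omega)$ is as close to $1$ as we wish when $L'$ and $n_0$ are large. The exponents below will not depend on $M_2$, $L'$ or $n_0$. For $y$ satisfying the first condition, let $\nu$ be the image of $\mu_y|_\Omega$ under $\mathbf t\circ\pi_y$. We claim that
$$\nu\{|\tilde g|\le\delta\}\le C\delta^c\qquad\text{if }|\nabla\tilde g|\ge1\text{ and }\|\tilde g\|_{C^{M_1}}\le\delta^{-1}\text{ on }\mathbf t(B).\tag{3.6}$$

We may assume that $\delta$ is small. Put $f=\tilde g\circ\mathbf t$ and $n=\lfloor\log(1/\delta)/(2\Lambda)\rfloor$. Lemma 3.2(1) and (3.3) give $N_j(f)\ge c'\delta^{1/2}$ for $j\le n$. The error term that Proposition 3.3 gives for $f$ is $O(\delta)$. So each $\xi\in\Omega$ has at least $n/3$ times $j\le n$ with $N_j(f)\le C_1\omega_j(f)$, where $C_1$ depends only on $\mathcal Y,M_1,L$.

This property of $j$ depends only on $y_j$. At such a time there is a continuation of length $R_1=R_1(C_1)$ on whose cylinder $|f|\ge\omega_j(f)/2>\delta$. A point with $|f|\le\delta$ avoids all these continuations. Using times spaced by $R_1$, we bound the probability of this by $(1-p_0^{R_1})^{\lfloor n/(3R_1)\rfloor}$. This proves (3.6).

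**(2.) Pieces and typical sequences.** Let $\psi$ be a $k$-piece of class $M_2$ in $\mathbb R^d$, with $1\le k\le d$. We first show:

$(*)$ The set $S_\rho(\psi)$ lies within distance $C\rho^{1/k}$ of at most $C\rho^{-k/(M_2-1)}$ pieces of dimension $k-1$.

Subdivide into cubes of side $\rho^{1/(M_2-1)}$. On each, replace $\psi$ by a Taylor polynomial $P$, with $C^1$ error $O(\rho)$. The set $S_{C\rho}(P)$ is semialgebraic of bounded complexity, and its $k$-volume is $O(\rho)$. Up to a set of smaller dimension, it splits into boundedly many semialgebraic graphs of bounded slope over open subsets of coordinate $k$-planes. By the volume bound, each point of such a graph is within $C\rho^{1/k}$ of its frontier, which has smaller dimension. Now (Y1) gives $(*)$.

We show by induction on $k<d$ that the $\delta$-neighborhood of a $k$-piece has $\nu$-measure at most $C\delta^{c_k}$. For $k=0$ this follows from (3.6). For $k\ge1$ put $\rho=\delta^a$, with $a>0$ small. By $(*)$, the neighborhood of $S_\rho(\psi)$ has measure at most $C\rho^{c_{k-1}/(2k)}$, provided $M_2$ is large.

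The remaining parameters are covered by $C\rho^{-k}$ balls of radius $c\rho$. By the inverse function theorem, the image of each ball lies in the zero set of a function $\tilde g$ with $|\nabla\tilde g|\ge1$ and $\|\tilde g\|_{C^{M_1}}\le C\rho^{-C(M_1)}$. For small $a$, apply (3.6) with $\delta^{1/2}$ in place of $\delta$. These balls then contribute at most $C\rho^{-k}\delta^{c/2}\le C\delta^{c/4}$. This closes the induction.

Finally, let $\psi$ be a $d$-piece in $\mathbb J$. Extend $\mathbf t$ to $\mathbb J$ with bounded norm, subdivide $\mathbf t\circ\psi$ into boundedly many pieces, and apply $(*)$ with $k=d$. For large $M_2$, which we now fix, this gives
$$\mu_y\big(\Omega\cap\{\operatorname{dist}(\pi_yx,S_\delta(\psi))\le3\delta\}\big)\le C\delta^{c_d}.\tag{3.7}$$

**(3.) All sequences.** Let $R$ be large. Choose $R'$ so that $|\pi_y-\pi_{y'}|\le\theta^R$ whenever $y$ and $y'$ share their last $R'$ letters. For each word $v$ of length $R'$, choose a past $y(v)$ ending in $v$ with $\mu_{y(v)}(\Omega^c)\le\mu(\Omega^c\mid v)$. Call a block $w$ of length $R$ following $v$ *good* if $\mu_{y(v)}(\Omega\mid[w])\ge1/2$. A block is bad with probability at most $C\mu(\Omega^c)$, and we choose $\Omega$ so that this is at most $1/4$.

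Put $\gamma=c_d\log(1/\theta)$. By (3.7), for every $y$ and $\psi$, the good blocks $w$ for which $\pi_y[w]$ meets $S_{\theta^R}(\psi)$ have total $\mu_y$-measure at most $Ce^{-\gamma R}$. Choose $M_3\ge M_2$ with $2d\Lambda/M_3\le\gamma/4$. By Lemma 3.4, a piece has at most $Ce^{\gamma R/4}$ successors along each block.

Let $\delta=\theta^Re^{-\Lambda Rl}$ and suppose that $z_0\in S_\delta(\psi)$. Passing to a successor multiplies the smallest singular value by at most $e^{\Lambda R}$. Hence there is a chain of successors $\psi=\psi_0,\dots,\psi_l$ with $z_{iR}\in S_{\theta^R}(\psi_i)$.

Give each bad block the weight $e^{-\gamma R}$ and each good block the weight $1$. By successive conditioning, the expected weighted number of chains is at most $(Ce^{-3\gamma R/4})^l$. So the sequences that admit a chain and have at most $l/2$ bad blocks have measure at most $(Ce^{-\gamma R/4})^l$. This is at most $2^{-l}$ for large $R$. The sequences with more than $l/2$ bad blocks have exponentially small measure, uniformly in $y$, by large deviations. Since $l$ is comparable to $\log(1/\delta)$, the proposition follows. ∎

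### 3.4. Large Deviations for Tameness

**Proposition 3.6 (Most Times Are Tame).** *For every $M$ and $\eta>0$ there are a past $y^*$ and constants $L,c$ such that, for large $n$,*
$$\mu_{y^*}\{\text{more than }\eta n\text{ of the pasts }y_1,\dots,y_n\text{ are not }(M,L)\text{-tame}\}\le e^{-cn}.$$

*Proof.* We may increase $M$. Choose a tame $y^*$, put $W_0=\Phi^{-1}(\mathbb R^d)$, and let $W_j$ be the preimage of $W_0$ under $F_{y^*,\xi_1\dots\xi_j}$ in the interior of $B$. This is a $d$-dimensional submanifold containing $J_{y_j}$.

An *$r$-disc* is an isometric copy of the graph of a map $\phi$ on the open $r$-ball in $\mathbb R^d$, with $\phi(0)=0$ and $|\partial^l\phi|\le r^{1-l}$ for $1\le l\le M$. Two points of a disc are joined inside it by a path of length at most twice their distance. If the disc lies in $W_j$, every path in $W_j$ that starts at its center and has length less than $r$ stays in the disc.

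Fix integers $\kappa$ and $\kappa'\ge2\kappa$, independent of $M$, with
$$\theta^\kappa\le e^{-2},\qquad e^{2\Lambda\kappa}\theta^{\kappa'}\le e^{-2}.$$
Let $H$ range over $H_0,2H_0,4H_0,\dots$, where $H_0$ is a large integer. For $j\ge0$ a multiple of $\kappa'H$, let $P(j,H)$ be the following statement:

> The set $\pi_{y_j}[\xi_{j+1}\dots\xi_{j+\kappa H}]$ lies in an $e^{-H}$-disc that is contained in $W_j$ and centered at a point of this set.

The statement $P(0,H)$ always holds. For $j>0$, let $j'$ be the largest multiple of $2\kappa'H$ smaller than $j$. Let $E(j,H)$ be the event that $P(j',2H)$ holds and $P(j,H)$ fails. It depends only on the letters up to time $j+\kappa H$. We claim that
$$\mu_{y^*}\big(E(j,H)\mid y_{j'}\big)\le e^{-c_1H},\tag{3.8}$$
with $c_1$ independent of $H_0$.

Condition on the letters up to $i_0=j'+2\kappa H$ and assume $P(j',2H)$. The central part of its disc is a piece. By Lemma 3.4, for each $i\in[i_0,j]$ the set $J_{y_i}$ is covered by at most $Ce^{4d\Lambda\kappa'H/M}$ pieces in $W_i$, determined by $y_i$. Precompose them in each variable with $t\mapsto3t^2-2t^3$, so that they degenerate at the boundary of the cube. This changes only constants.

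Apply Proposition 3.5 with $\delta=e^{-H/4}$. If $M$ and $H_0$ are large, then outside an event of probability $e^{-c_1H}$, no $z_i$ with $i_0\le i\le j$ lies in any of the sets $S_\delta$. In that case the inverse function theorem gives a $c\delta^3$-disc in $W_i$ centered at $z_i$. In particular there is an $e^{-H}$-disc $W_i'\subset W_i$ centered at $z_i$.

It remains to show that the cylinder in $P(j,H)$ lies on this sheet of $W_j$. Let $z_i'$ be the orbit of a sequence agreeing with $\xi$ up to time $j+\kappa H$. The points $z_{j'}$ and $z'_{j'}$ are joined in $W_{j'}$ by a path of length at most $4\theta^{\kappa'H}$. Its preimage at time $i_0$ has length at most $4e^{-2H}$, so $z'_{i_0}\in W'_{i_0}$.

If $z_i'\in W_i'$ and $i<j$, join it to $z_i$ in $W_i'$ by a path of length at most $4\theta^{\kappa H}$. The preimage of this path at time $i+1$ has length at most $4e^{\Lambda-2H}<e^{-H}$. Hence $z'_{i+1}\in W'_{i+1}$. By induction $P(j,H)$ holds, which proves (3.8).

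If $P(j,H_0)$ holds, the pasts $y_i$ with $\kappa H_0\le i-j\le(\kappa+\kappa')H_0$ are $(M,L)$-tame, for some $L=L(H_0)$. If it fails, pass from $(j,H)$ to $(j',2H)$ repeatedly until $P$ holds. This happens at time $0$ at the latest. Thus every non-tame time $i\ge\kappa H_0$ lies in an interval
$$I(j,H)=[\,j-2\kappa'H,\ j+4\kappa'H\,]$$
with $j\le i$ for which $E(j,H)$ occurs.

If there are more than $\eta n$ non-tame times, the Vitali covering lemma gives disjoint intervals of this kind with $\sum H\ge\eta n/(20\kappa')$. By (3.8), a prescribed disjoint family occurs with probability at most $e^{-c_1\sum H}$. The sum over all such families is at most
$$e^{-c_1\eta n/(40\kappa')}\prod_{j=1}^n\Big(1+\sum_He^{-c_1H/2}\Big).$$
This is exponentially small when $H_0$ is large. ∎

## 4. Temporal Distance at the Scale of the Wavelength

We now translate Section 3 into estimates for $D$. They show first that finite order is a uniform property, and then that typical sequences contain many words on which $D$ is comparable to a given wavelength.

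**Proposition 4.1 (Regularity of the Temporal Distance).** *Given a Gibbs measure $\mu$ and $\varepsilon,A>0$, there are $\theta<1$ and $\Lambda$ with the following property. For every $\eta>0$ there are $M,C,c$ such that, for large $n$ and all $\xi$ outside a set of measure $e^{-cn}$, there exist $m\le M$ and a set $\mathcal G$ containing all but $\eta n/(m+1)$ of the integers in $[\varepsilon n,An]$ for which*
$$D(\xi_i\dots\xi_ju)\le C\theta^{|u|}D(i,j)+e^{-An},\tag{4.1}$$
$$D(i,j)\le Ce^{\Lambda(m+1)(j'-j)}\big(D(i,j')+e^{-An}\big).\tag{4.2}$$
*Here $i\le-\varepsilon n$, the times $j\le j'$ lie in $\mathcal G$, and $u$ is any word. The mirror statement, with left and right exchanged, also holds.*

*Proof.* Choose the jet order $p$ with $\theta_0^{p\varepsilon}\le e^{-A-1}$. This fixes $\theta$ and $\Lambda$. By Proposition 3.5, we may apply Proposition 3.3 with $\mathcal Y$ the set of all pasts and with parameters $\varepsilon$, $A+1$, $\eta/2$. This gives $M$.

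Replace the letters of $\xi$ before time $-\lceil\varepsilon n\rceil$ by $y^*$ and a connecting word of fixed length, and call the result $\tilde\xi$. By Proposition 3.6, outside a set of exponentially small measure, $\tilde\xi$ has at most $\eta n/(2M+2)$ non-tame times in $[0,An]$. Let $m$ and $\mathcal G$ be given by Proposition 3.3 for $\tilde\xi$, and restrict $\mathcal G$ to $[\varepsilon n,An]$.

Let $y',y''$ be pasts ending in $\xi_i\dots\xi_0$. Take $f$ from Proposition 2.2(3) for the past of $\tilde\xi$, normalized by $f(z_0)=0$. Up to errors $O(e^{-(A+1)n})$, we have
$$\tfrac12D(i,j)\le\sup_{y',y''}\omega_j(f)\le D(i,j),\qquad D(\xi_i\dots\xi_ju)\le C\theta^{|u|}\sup_{y',y''}N_j(f).$$
Proposition 3.3 now gives (4.1) and (4.2). The mirror statement is the same assertion for the reversed flow. ∎

**Lemma 4.2 (Finite Order Is Uniform).** *If the temporal distance has finite order, then $D(v)\ge e^{-C|v|}$ for every nonempty word $v$.*

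*Proof.* For some Gibbs measure and some $a>0$, the event $D(-n,2n)\ge e^{-an}$ has probability bounded below for large $n$. Apply Proposition 4.1 with $\varepsilon=1$, $A=a+4$ and $\eta=1/(2\Lambda)$.

Let $|v|\le\beta n$. Require in addition that $v$ occur after time $2n$ and a connecting word of fixed length. The resulting event has probability at least $c'p_0^{\beta n}$, which exceeds $e^{-cn}$ for small $\beta$. So it contains a non-exceptional $\xi$.

Let $j$ be the last element of $\mathcal G$ before $2n$, and let $j'$ be the first one after the end of $v$. Then
$$(m+1)(j'-j)\le(M+1)(\beta n+C)+\eta n.$$
For small $\beta$ and large $n$, (4.2) and (2.1) give $D(v)\ge D(-n,j')\ge e^{-(a+2)n}$. Take $n=\lceil|v|/\beta\rceil$. Short words are covered by (2.1). ∎

Given $b\in\mathbb R$ and constants $C_0\ge1$ and $\theta<1$, call a word $w$ *active* if
$$C_0^{-1}\le|b|D(w)\le1\quad\text{and}\quad|b|D(uw),\ |b|D(wu)\le C_0\theta^{|u|}\ \text{ for all }u.\tag{4.3}$$

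**Proposition 4.3 (Many Active Words).** *Assume finite order, and let $\mu$ be any Gibbs measure. There are $C_0,\theta,c$ such that the following holds for large $|b|$. Outside a set of measure $|b|^{-c}$, the first $\lceil C_0\log|b|\rceil$ letters of a future contain at least $c\log|b|$ active subwords with distinct starting positions.*

*Proof.* Put $n=\lceil\log|b|\rceil$. By Lemma 4.2 and (2.1), we can choose $\varepsilon<1$ and $A\ge3$ so that
$$|b|D(w)>1\ \text{ if }|w|\le5\varepsilon n,\qquad|b|D(w)\le1\ \text{ if }|w|\ge(A-1)n.$$
Apply Proposition 4.1 and its mirror statement, with $\eta$ small in terms of $\varepsilon,\theta,\Lambda$. We obtain $m$ and $\mathcal G$, and a set $\mathcal I\subset[-2\varepsilon n,-\varepsilon n]$ with at least $3\varepsilon n/4$ elements on which the mirror of (4.1) holds.

For $i\in\mathcal I$, let $j(i)$ be the first $j\in\mathcal G$ with $|b|D(i,j)\le1$. It exists and has a predecessor in $\mathcal G$, at distance $\ell$ say. Since $(m+1)(\ell-1)\le\eta n$, the error term in (4.2) is negligible, and
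$$(2C)^{-1}e^{-\Lambda(m+1)\ell}\le|b|D(i,j(i))\le1.\tag{4.4}$$
If $i_1<i_2$ have the same $j=j(i)$, the mirror of (4.1) gives $|b|D(i_1,j)\le C\theta^{i_2-i_1}+e^{-2n}$. Together with (4.4), this yields
$$(i_2-i_1)\log(1/\theta)\le\Lambda(m+1)\ell+\log(4C^2).$$

Hence there is a constant $Q$ such that a gap of length $\ell>Q$ accounts for at most $2\Lambda(m+1)(\ell-1)/\log(1/\theta)$ indices $i$. All these gaps together account for at most $2\Lambda\eta n/\log(1/\theta)\le\varepsilon n/4$ indices.

For at least $\varepsilon n/2$ indices we therefore have $\ell\le Q$, and (4.4) gives the first condition in (4.3). For the others, (4.1), its mirror and (2.1) give the bound
$$\min\big(C\theta^{|u|}+e^{-2n},\ Ce^n\theta^{|u|}\big)\le C'\theta^{|u|/2}.$$
Increase $\theta$ and use the shift invariance of $\mu$. ∎

## 5. Proof of the Main Theorem

In Section 5.1 we show that each active word produces cancellation in the transfer operator. Section 5.2 derives Theorem 1.1 by standard arguments.

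Fix a Hölder potential $V$. After adding coboundaries, we may assume that $\tau>0$ depends only on the future. The function $\int_0^\tau(V-\Pr(V))$ is cohomologous to a function $g$ of the future such that the operators
$$\mathcal L_sf(x)=\sum_ae^{(g-s\tau)(ax)}f(ax)$$
satisfy $\mathcal L1=1$ for $\mathcal L=\mathcal L_0$; see [PP90]. Let $\mu$ be the Gibbs measure of $g$. Let $|\cdot|_\theta$ be the symbolic Hölder seminorm, with $\theta$ sufficiently close to $1$. Put $\|f\|_\theta=\|f\|_\infty+|f|_\theta$ and $\|f\|_{(b)}=\max(\|f\|_\infty,|f|_\theta/|b|)$. Subscripts on $g$ and $\tau$ denote Birkhoff sums.

### 5.1. The Dolgopyat Estimate

**Theorem 5.1 (Dolgopyat Estimate).** *Assume finite order. There are $\varepsilon,b_0,C>0$ and $\rho<1$ such that*
$$\|\mathcal L_s^k\|_\theta\le|\operatorname{Im}s|^C\rho^k\qquad\text{for }|\operatorname{Re}s|\le\varepsilon,\ |\operatorname{Im}s|\ge b_0,\ k\ge0.$$

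*Proof.* Let $\|f\|_{(b)}\le1$, and now write $f_k=\mathcal L_{-ib}^kf$. We construct majorants
$$|f_k|^2\le G_k,\qquad G_0=1,\qquad G_k=\chi_k\,\mathcal LG_{k-1},$$
where $\chi_k$ takes the values $1$ and $1-\kappa$, and $0<\kappa\le1-\theta$. Wherever $\chi_k=1$, the inequality propagates by Cauchy–Schwarz. We put $\chi_k=1$ for $k\le k_0=\lceil C_1\log|b|\rceil$, with $C_1$ large.

**(1.) Regularity.** For futures $x,x'$ with the same first letter and a past $y$, put
$$\phi_y(x,x')=\sum_{l\ge1}\big[\tau(\sigma^{-l}yx')-\tau(\sigma^{-l}yx)\big].$$
Then $\phi_{y'}-\phi_y=\Delta(y,y';x,x')$. Set
$$E_k(x,x')=\sup_y|f_k(x')-e^{ib\phi_y(x,x')}f_k(x)|.$$
Let $x,x'\in[v]$. Since $\phi_{ya}(x,x')=\tau(ax')-\tau(ax)+\phi_y(ax,ax')$, a termwise comparison gives
$$E_k(x,x')\le\sum_ae^{g(ax')}\Big[E_{k-1}(ax,ax')+\big(|b|D(v)+C\theta^{|v|}\big)|f_{k-1}(ax)|\Big].$$

Suppose that $\theta^{|v|}\le\gamma$ and $|b|D(uv)\le\gamma\theta^{|u|}$ for all $u$. Iterating and using bounded distortion, we get
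$$E_k(x,x')\le C\gamma\sum_{l=1}^k\theta^l\,\mathcal L^l|f_{k-l}|(x)+C|b|\theta^k.$$
We have $\mathcal L^l|f_{k-l}|\le\theta^{-l/2}G_k^{1/2}$ and $G_k\ge\theta^k$. So for $k\ge k_0/2$, fixed $\gamma$ and large $|b|$,
$$E_k(x,x')\le C\gamma\,G_k(x)^{1/2},\tag{5.1}$$
with $C$ independent of $\gamma$ and $\kappa$.

**(2.) Cancellation.** We claim that there are $R$ and $\delta>0$ with the following property. For each $k>k_0$ and each active $w$, there is a word $e$ of length $R$ such that
$$|f_k|^2\le(1-\delta)H\quad\text{on }[we],\qquad\text{where }H=\mathcal L^RG_{k-R}.\tag{5.2}$$

Choose two pasts $y,y'$ and two futures realizing $D(w)$. Let $e,e'$ be the first $R$ letters of these futures after $w$. By (4.3), for large $R$,
$$(2C_0)^{-1}\le|b\Delta(y,y';x,x')|\le1\qquad(x\in[we],\ x'\in[we']).\tag{5.3}$$
Suppose that (5.2) fails at both $x$ and $x'$. By symmetry we may assume $H(x)\ge H(x')$. At $x$, and likewise at $x'$,
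$$\sum_{|a|=R}e^{g_R(ax)}\Big[\big|e^{ib\tau_R(ax)}f_{k-R}(ax)-f_k(x)\big|^2+\big(G_{k-R}-|f_{k-R}|^2\big)(ax)\Big]=H(x)-|f_k(x)|^2<\delta H(x).$$
All terms are nonnegative. Put $\gamma=C_0\theta^R\le1$ and $\delta=\gamma^2\min e^{g_R}$. Then every branch $e^{ib\tau_R(ax)}f_{k-R}(ax)$ is within $\gamma H(x)^{1/2}$ of $f_k(x)$, and $G_{k-R}(ax)\le5H(x)$.

Let $a$ be the last $R$ letters of $y$, and apply (5.1) at time $k-R$ with $v=aw$. This gives
$$|f_k(x')-e^{ib\phi_y(x,x')}f_k(x)|\le C\gamma H(x)^{1/2}.$$
The same holds for $y'$. Since $|f_k(x)|^2>(1-\delta)H(x)$, subtraction yields $|e^{ib\Delta}-1|\le C\gamma$. For large $R$ this contradicts (5.3), which proves the claim.

Choose $\kappa$ with $(1-\kappa)^R\ge1-\delta$. Define $\chi_k=1-\kappa$ on the union of the cylinders in (5.2), and $\chi_k=1$ elsewhere. Then $G_k\ge(1-\kappa)^RH$, so the bound $|f_k|^2\le G_k$ persists.

**(3.) Decay.** Let $n=\lceil C_0\log|b|\rceil$. By duality,
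$$\int G_{k_0+n}\,\mathrm d\mu=\int\prod_{i=1}^n\chi_{k_0+i}(\sigma^{i-1}x)\,\mathrm d\mu(x).$$
Reveal the letters of $x$ from left to right. When an active subword ends whose starting position $i\le n$ has not been used before, make a *trial*: check whether the next $R$ letters form the word $e$ assigned to it at time $k_0+i$. Begin no other trial until these letters are revealed. Each trial succeeds with conditional probability at least $p_0^R$, and each success contributes its own factor $1-\kappa$.

By (4.3), only boundedly many active subwords end at any one position. Hence Proposition 4.3 gives at least $c'\log|b|$ trials outside a set of measure $|b|^{-c}$. It follows that
$$\int|f_{k_0+n}|^2\,\mathrm d\mu\le|b|^{-c}+(1-\kappa p_0^R)^{\lfloor c'\log|b|\rfloor}\le|b|^{-c''}.$$

The spectral gap of $\mathcal L$ and the Lasota–Yorke inequality [PP90, Chapter 2] give, for some $\rho_0<1$,
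$$\|\mathcal L^k|h|\|_\infty\le\int|h|\,\mathrm d\mu+C\rho_0^k\|h\|_\theta,\qquad|\mathcal L^k_{-ib}h|_\theta\le C|b|\,\|h\|_\infty+\theta^k|h|_\theta.$$
Applying these in turn, we get $\|\mathcal L_{-ib}^k\|_{(b)}\le|b|^{-c}$ for all $k\ge C_2\log|b|$.

Take $k=\lceil2C_2\log|b|\rceil$. On the disc $|s+ib|\le1$, the holomorphic function $s\mapsto\mathcal L_s^k$ has norm at most $|b|^C$. On the vertical diameter its norm is at most $C|b|^{-c}$. By the two-constants theorem, its norm is at most $|b|^{-c/2}$ on a fixed smaller disc. Taking powers proves the theorem. ∎

### 5.2. Completing the Proof

Suppose that $\mathcal L_{ib}$ has spectral radius $1$ for some real $b\ne0$. Then $b\tau$ is cohomologous to a constant plus a continuous $2\pi\mathbb Z$-valued function [PP90, Chapter 4]. Hence $b\Delta$ takes values in $2\pi\mathbb Z$. This is impossible, because $D(w)$ is positive and tends to $0$ as $|w|\to\infty$.

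Combine this with Theorem 5.1 and perturbation theory at $s=0$. After decreasing $\varepsilon$, the resolvent $(1-\mathcal L_s)^{-1}$ is holomorphic in $\operatorname{Re}s>-\varepsilon$ apart from a simple pole at $0$, and it grows polynomially in $\operatorname{Im}s$.

*Conclusion 1.* For a complex Hölder function $\psi$, put $Y_k(\psi)=\sum_{\sigma^kx=x}e^{\psi_k(x)}$, and let $L_\psi$ be the transfer operator with weight $e^\psi$. Ruelle's lemma (see [PS98]) states that
$$|Y_k(\psi)|\le C(1+|\psi|_\theta)\sum_{l=1}^k\big(\theta e^{\Pr_\sigma(\operatorname{Re}\psi)}\big)^l\,\|L_\psi^{k-l}\|_\theta,$$
with $C$ locally uniform in $\operatorname{Re}\psi$. Let $\hat f$ be a function of the future cohomologous to $\int_0^\tau f$, and put
$$\log\zeta(s,z)=\sum_{k\ge1}\frac1kY_k(g-s\tau+z\hat f).$$
For small $\varepsilon$, this series converges near each $(s,0)$ with $\operatorname{Re}s>-\varepsilon$ and $s$ outside a small disc about $0$. At $z=0$ it grows polynomially in $\operatorname{Im}s$. Near $(0,0)$, the function
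$$\log\zeta+\log\big(1-e^{\Pr_\sigma(g-s\tau+z\hat f)}\big)$$
is holomorphic [PP90, Chapter 5]. Therefore $\partial_z\log\zeta(s,0)-s^{-1}\int f\,\mathrm d\mu_V$ is holomorphic in $\operatorname{Re}s>-\varepsilon$.

Take $V=V_0$. By hyperbolicity,
$$|\det(\mathrm{id}-\mathcal P_\gamma)|^{-1}=e^{\int_\gamma V_0}\big(1+O(e^{-cT_\gamma})\big).$$
The orbits miscounted by the coding lie in a proper closed invariant set. Such a set has strictly smaller pressure, since the unique equilibrium state has full support. Hence $Z_f(\lambda_1+s)-\partial_z\log\zeta(s,0)$ is given by a series converging absolutely in $\operatorname{Re}s>-\varepsilon$, for small $\varepsilon$ independent of $f$. This proves the statement about $Z_f$. The case $f=1$ gives the statement about resonances.

*Conclusion 2.* We follow [Po85, Do98]. Consider observables $f_1,f_2$ on the suspension that depend only on the future and the height, with Hölder norms at most $L$. Up to an entire term bounded on vertical strips, the Laplace transform of their correlation is
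$$\frac1{\int\tau\,\mathrm d\mu}\int f_{2,s}\;\mathcal L_s(1-\mathcal L_s)^{-1}f_{1,-s}\,\mathrm d\mu,\qquad f_{i,s}(x)=\int_0^{\tau(x)}e^{-sr}f_i(x,r)\,\mathrm dr.$$
Shifting the contour shows that the correlation, mollified in time at scale $\delta$, differs from its limit by $O(L^2\delta^{-C}e^{-\varepsilon t/2})$.

For Hölder functions on $K$, mollification changes the correlation by $O(\delta^\alpha)$. After composition with $\varphi_T$, such functions are within $O(e^{-cT})$ of observables of the above type with $L=O(e^{CT})$. Take $T$ and $\log(1/\delta)$ to be small multiples of $t$.

*Conclusion 3.* Take $V=0$. The holomorphic continuation and polynomial bound for $\log\zeta(s,0)$ give the prime orbit theorem for the suspension, with a power saving, by the contour argument of [PS98]. The miscounted orbits grow at a rate smaller than $h$. This completes the proof of Theorem 1.1. ∎

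## 6. Spectral Gap for Convex Obstacles

To prove Theorem 1.2 it remains to verify that the temporal distance has finite order. We use time-reversal symmetry and the convexity of the obstacles.

Under the no-eclipse condition, the trapped set is a basic set [Ik88, Mo91, DSW24]. Each sequence $(\xi_i)$ in $\{1,\dots,r\}$ with $\xi_i\ne\xi_{i+1}$ is the itinerary of a unique trajectory. Its reflection points $q_i$ depend Hölder continuously on the sequence, and its reflections are uniformly non-grazing. This gives a coding with $\tau=|q_1-q_0|$.

**Lemma 6.1 (Billiards Have Finite Order).** *There are $C,c>0$ with $D(v)\ge ce^{-C|v|}$ for every word $v$.*

*Proof.* Let $q$ be a trapped trajectory, and let $e_i$ be the unit vector from $q_i$ to $q_{i+1}$. The reflection law reads $e_i-e_{i-1}=c_i\nu(q_i)$, where $\nu$ is the outer unit normal and $c_i\ge c$. Let $p_i\in O_{\xi_i}$ be points with $p_i-q_i\to0$ exponentially as $|i|\to\infty$. Then $|p_{i+1}-p_i|\ge\langle e_i,p_{i+1}-p_i\rangle$. Summation by parts and uniform convexity give
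$$\sum_i\big(|p_{i+1}-p_i|-|q_{i+1}-q_i|\big)\ge\sum_ic_i\langle\nu(q_i),q_i-p_i\rangle\ge c\,|p_0-q_0|^2.\tag{6.1}$$

Let $|v|=n$. Since $r\ge3$, there are sequences $(x_i)_{i\ge0}$ and $(x_i')_{i\ge0}$ that begin with $v$ and satisfy $x_n\ne x_n'$. Let $q$, $q'$ and $p$ be the trajectories with the respective itineraries
$$\dots x_2x_1x_0x_1x_2\dots,\qquad\dots x_2'x_1'x_0x_1'x_2'\dots,\qquad\dots x_2'x_1'x_0x_1x_2\dots$$
Together with the time reversal of $p$, they are the four corners of a temporal distance $\Delta$ with $|\Delta|\le D(v)$.

The polygons $(p_{|i|})_i$ and $(p_{-|i|})_i$ together have the same edges as $p$ and its reversal. Compare the first with $q$ and the second with $q'$. By (6.1),
$$-\Delta\ge c\big(|p_0-q_0|^2+|p_0-q_0'|^2\big)\ge\frac c2\,|q_0-q_0'|^2.$$

By uniqueness, $q$ and $q'$ are symmetric under time reversal, so both leave $O_{x_0}$ along the normal. Their initial conditions are therefore within $C|q_0-q_0'|$ of each other. After $n$ reflections they lie on different obstacles. The billiard map is Lipschitz on the trapped set, so $|q_0-q_0'|\ge ce^{-Cn}$. ∎

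Theorem 1.2 follows from Lemma 6.1 and Theorem 1.1.

We close by comparing these results with earlier work. Morita [Mo91] developed the symbolic dynamics of planar open billiards, and Stoyanov [St01] proved exponential mixing for them. In higher dimensions, Stoyanov established Dolgopyat estimates for basic sets with Lipschitz laminations, under further distortion and non-integrability conditions [St11]. He applied them to open billiards under pinching or regularity assumptions [St12], and his non-integrability argument already exploits time reversal. Theorem 1.2 needs none of these assumptions. Estimates of this type also enter the work of Petkov and Stoyanov [PS10] on the resolvent of the Dirichlet Laplacian.

Without regularity of the foliations, exponential mixing was proved for contact Anosov flows by Liverani [Li04], and for their general Gibbs measures by Stoyanov [St25]. Tsujii and Zhang [TZ23] proved it for mixing Anosov flows in dimension three. In all these cases $K$ is the whole manifold. Propositions 3.5 and 3.6 are what allow an arbitrary fractal trapped set here.
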